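# Stability of multi-catenoids for the hyperbolic vanishing mean curvature equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and any $N$ distinct subluminal velocities, we construct a future-global timelike hypersurface of vanishing mean curvature in $\mathbb R^{1+(n+1)}$ that consists of two hyperplanes joined by $N$ necks. Each neck converges to a catenoid moving with the assigned velocity. We prove that these configurations are asymptotically stable, up to modulation, for a codimension $N$ set of perturbations. No symmetry is assumed, and the velocities need not be small or collinear. The proof uses modulation by boosts about a common origin, a slow feedback law for the parameters, and a top order energy estimate whose growth rate does not depend on the number of derivatives.

## 1. Introduction

A timelike hypersurface of Minkowski space that is critical for area solves the *hyperbolic vanishing mean curvature* (HVMC) equation. This is a quasilinear wave equation, and the catenoid is its basic soliton. The stability of one catenoid is known in all dimensions $n\ge3$. In this paper we prove existence and stability of solutions containing any number of catenoids. The result includes $n=3$, where the necks interact at long range.

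### 1.1. Stability problems for the HVMC equation

Hyperplanes are stable by the work of Brendle [B] and Lindblad [L]. The catenoid was studied in rotational symmetry by Krieger–Lindblad [KL] and by Donninger–Krieger–Szeftel–Wong [DKSW], who proved codimension one stability for $n=2$. Codimension one stability without symmetry is due to Lührmann–Oh–Shahshahani [LOS] for $n\geq5$, to Oh–Shahshahani [OS] for $n=3$, and to Tang [T] for $n=4$.

These results concern one neck. Several necks between two ends cannot be at rest: by Schoen's theorem [S], a connected complete minimal hypersurface with two ends that is regular at infinity is a catenoid. We are not aware of an earlier global solution with several catenoidal necks.

### 1.2. The Riemannian catenoid

The catenoid $\underline{\mathcal C}\subset\mathbb R^n_y\times\mathbb R_z$ is parameterized by $(r(\rho)\omega,z(\rho))$, $(\rho,\omega)\in\mathbb R\times\mathbb S^{n-1}$, where
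$$r(0)=1,\quad z(0)=0,\quad z'=r^{1-n},\quad r'^2=1-r^{2-2n},\quad r''=(n-1)r^{1-2n}.$$
Its metric is $\underline g=d\rho^2+r^2g_{\mathbb S^{n-1}}$. It is the union of the graphs $z=\pm(h-G(r))$, where $G(r)=\int_r^\infty(x^{2n-2}-1)^{-1/2}dx$ and $h=G(1)$. Its unit normal is $(\nu,r')$ with $\nu=-r^{1-n}\omega$, and its stability operator is
$$\underline H=\Delta_{\underline g}+V_0,\qquad V_0=n(n-1)r^{-2n}.$$
The components of $\nu$ are $L^2$ zero modes. The catenoid has index one [TZ], so $\underline H$ has exactly one positive eigenvalue $\mu^2$. The normalized eigenfunction $\varphi$ is radial and decays exponentially.

Write points of $\mathbb R^{1+(n+1)}$ as $(X,z)$ with $X\in(\mathbb R^{1+n},\eta)$. In the forward light cone put $s=\sqrt{-\eta(X,X)}$ and $\mathbb H^n=\{s=1\}$. For a velocity $e\in\mathbb H^n$ write $X=te+y$ with $y\in e^\perp\cong\mathbb R^n$. The solution $\mathcal C_e=\{(y,z)\in\underline{\mathcal C}\}$ is the catenoid moving with velocity $e$. All the $\mathcal C_e$ are asymptotic to the same hyperplanes $\{z=\pm h\}$.

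### 1.3. First statement of the main theorem

**Theorem 1.1.** *Let $n\ge3$ and let $e_1^+,\dots,e_N^+\in\mathbb H^n$ be distinct. There is a smooth, properly embedded, timelike hypersurface $\mathcal M$ of vanishing mean curvature in a half-space $\{X^0>t_*\}$, whose time slices are two sheets joined by $N$ necks, with the following properties.*

- *There are timelike curves $\gamma_j$ with $\dot\gamma_j(t)\to e_j^+$ such that $\mathcal M-(\gamma_j(t),0)\to\mathcal C_{e_j^+}$ in $C^2_{\rm loc}$ as $t\to\infty$.*
- *Far from these curves, $\mathcal M$ converges uniformly to $\{z=\pm h\}$.*
- *$\mathcal M$ is asymptotically stable, up to modulation, under a codimension $N$ set of perturbations without symmetry, in the sense of Theorem 1.2.*

### 1.4. Overall scheme and main difficulties

We write the solution as a normal graph $\phi$ over a modulated profile and solve forward in time.

1. *Several rest frames.* No Killing field follows all the necks, but the scaling field $S$ nearly does. We foliate by hyperboloids, flattened near each neck, and use $S$ as multiplier and commutator.

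2. *Modulation.* We move each neck by a time-dependent boost about the origin. The geometry near the neck then depends only on its velocity $w$ relative to the radial expansion. This velocity decays forward in time.

3. *Long range interaction.* For $n=3$ we can only expect $w\sim t^{-1}$, and several terms are borderline. We gain a power of $t$ by correcting the trajectories only on the time scale $t^{1/20}$. A parity argument removes the $w^2$ term from the force.

4. *Derivative loss.* Trapping and quasilinearity cost derivatives. Since the necks recede from each other, the deformation tensor of our time direction is almost nonnegative. As a result $K$ derivatives of $\phi$ grow at most like $t^{C_0}$, with $C_0$ independent of $K$. By interpolation, a fixed loss of derivatives costs an arbitrarily small power of $t$.

5. *Unstable modes.* The $N$ growing modes are removed by a topological shooting argument.

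### 1.5. The profile

Fix distinct $e_1,\dots,e_N\in\mathbb H^n$, with associated coordinates $(t_j,y_j)$, and put $r_j=|y_j|$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac34,\infty)$. Let $c>0$ be so small that the cones $\{r_j\le4ct_j\}$ are disjoint, and set $\chi_{k,j}=\chi(\frac{r_j}{ct_j}-k)$. The time function and the profile are
$$\tau=s+\sum_j\chi_{3,j}(t_j-s),\qquad \mathcal Q=\Big\{z=\pm\Big(h-\sum_j\chi_{1,j}G(r_j)\Big),\ \min_j r_j\ge1\Big\}.$$
We work where $\tau$ is large and write $\Sigma_\tau$ for the level sets of $\tau$ in $\mathcal Q$. The region $\Gamma_j=\mathcal Q\cap\{r_j\le3ct_j\}$ has coordinates $(t,\rho,\omega)$, with $t=t_j=\tau$. They identify it with a subset of $\mathbb R\times\underline{\mathcal C}$.

Let $f(\rho)$ be smooth, odd and nondecreasing, with $f=0$ for $r\le\frac32$ and $f=r/r'$ for $r\ge2$. This is possible because $(r/r')'>0$ when $r^{2n-2}>n$. Let $S$ be the vector field on $\mathcal Q$ that equals $t\partial_t+f\partial_\rho$ on each $\Gamma_j$ and $X^\mu\partial_\mu$ elsewhere. Then $S\tau=\tau$. Put $T=S/\tau$.

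For $w\in e_j^\perp$ let $\mathsf B(w)$ be the boost generator with $\mathsf B(w)e_j=w$ and $\mathsf B(w)y=(w\cdot y)e_j$. Given small curves $w_j(t)\in e_j^\perp$, define
$$\dot\Lambda_j=t^{-1}\Lambda_j\mathsf B(w_j),\quad\Lambda_j(\tau_0)=I,\qquad \Theta(X,z)=\Big(\exp\Big(\sum_j\chi_{3,j}\log\Lambda_j(\tau)\Big)X,\ z\Big).$$
The modulated profile is $\Theta(\mathcal Q)$. Its $j$-th neck is centered on $\gamma_j(t)=t\Lambda_j(t)e_j$. Let $\mathbf N$ be its unit normal, equal to $\pm\partial_z$ on the flat parts $\{z=\pm h\}$.

### 1.6. Second statement of the main theorem

**Theorem 1.2.** *Let $n\ge3$, let $e_1,\dots,e_N\in\mathbb H^n$ be distinct, and let $0<\delta<\frac1{100}$. There are $K$ and $c$ such that the following holds for all large $\tau_0$.*

*(a) Let $\phi_0,\phi_1\in C_c^\infty(\Sigma_{\tau_0})$ satisfy $\|\phi_0\|_{H^{K+1}}+\|\phi_1\|_{H^K}\le\tau_0^{-3}$. There are $\sigma\in[-\tau_0^{-2},\tau_0^{-2}]^N$, smooth curves $w_j$ vanishing near $\tau_0$, and a smooth function $\phi$ on $\mathcal Q\cap\{\tau\ge\tau_0\}$ with*
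$$\phi=\phi_0+\sum_j\sigma_j\chi_{1,j}\varphi,\qquad T\phi=\phi_1\qquad\text{on }\Sigma_{\tau_0},\tag{1.1}$$
*such that $\Theta+\phi\mathbf N$ is a timelike embedding of vanishing mean curvature. Moreover, there are Lorentz transformations $\Lambda_j^+$ such that, on $\Sigma_\tau$,*
$$\|\nabla\phi\|_{L^2}+\|\phi\|_{L^\infty}\lesssim\tau^{-\frac12+\delta},\qquad \|\nabla\phi\|_{L^\infty}+\|\nabla^2\phi\|_{L^\infty}+|w_j|+|\Lambda_j-\Lambda_j^+|\lesssim\tau^{-1+\delta}.$$

*(b) If $\phi_0=\phi_1=0$, the final velocities $\Lambda_j^+e_j$ can be made equal to any given distinct $e_j^+$, by choosing the $e_j$ close to the $e_j^+$.*

**Remark 1.3.** Since $\Theta$ is the identity near $\Sigma_{\tau_0}$, the data (1.1) do not depend on the modulation. As in [OS], codimension $N$ means that one parameter is adjusted for each unstable mode. We do not prove uniqueness or regularity of $\sigma$.

**Remark 1.4.** The theorem gives $\gamma_j(t)=t\Lambda_j^+e_j+O(t^\delta)$. For $n=3$ and $N\geq2$ one expects an inverse square force and hence a logarithmic correction, as in [Ka]. We do not prove this. For $N=1$, the papers [LOS, OS, T] obtain faster rates for a different class of data.

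### 1.7. Further discussion

For the semilinear energy-critical wave equation, multi-solitons were constructed backward from infinite time by Martel–Merle [MM] in dimension five and by Kadar [Ka] in dimension three. See [MM2] for a classification with collinear velocities. Finite codimension asymptotic stability of multi-solitons was proved by Chen–Jendrej [CJ] for semilinear Klein–Gordon equations, whose solitons interact exponentially weakly.

Several of our tools are borrowed. The Darboux transform on the first spherical harmonics is used in [OS]. Smoothed parameters and leaves that are flat near a soliton appear in [LOS, OS], and leaves adapted to several solitons in [Ka]. Deriving local decay from the scaling field follows [KS, MTT]. Pairing a high order energy bound with low order decay goes back to [KP], and the shooting argument follows [CMM].

### 1.8. Outline of the paper

Section 2 contains the linear estimates on one catenoid. Sections 3 and 4 derive the equations and define the parameters. Section 5 reduces the theorems to a bootstrap proposition, which is proved in Sections 6–9.

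## 2. Preliminaries

### 2.1. Notation and conventions

Let $g$ and $A$ be the metric and second fundamental form of $\Theta(\mathcal Q)$, pulled back to $\mathcal Q$. Let $\nabla$ be the connection of $g$, $\mathbf n$ the future unit normal of $\Sigma_\tau$, and $\bar\nabla$ the gradient along $\Sigma_\tau$. Tensors are measured with $g+2\mathbf n\otimes\mathbf n$, and $\mathcal L$ denotes the Lie derivative. We write $\|\cdot\|$ for the spatial $L^2$ norm, and set
$$R=\min(\tau,r_1,\dots,r_N),\qquad \|u\|_k=\|R^{-1}u\|+\sum_{i=1}^k\|\nabla^iu\|.$$
On $\mathcal Q$, time norms are taken over $I_\tau=[\max(\tau_0,\tau/2),\tau]$. On $\Gamma_j$ we drop the index $j$, write $\langle\cdot,\cdot\rangle$ for the pairing of $L^2(\underline{\mathcal C})$, and put $P_0=-\partial_t^2+\underline H$.

A constant $C_0=C_0(n)\geq2$ is fixed in Section 9. The other constants are chosen in this order: $\epsilon$ small, $K$ with $(C_0+4)(n+6)\le\epsilon(K-1)$, $c$ small, and $\tau_0$ large.

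Implicit constants may depend on $\epsilon,K,c$ but not on $\tau_0$. They are locally uniform in the $e_j$. The one exception is the symbol $O(c)$, whose constant depends only on $n$ and $N$ once $\tau_0$ is large. We write $\tau^{\gamma+}$ for $\tau^{\gamma+C\epsilon}$ with $C$ absolute, and take $\epsilon$ so small that each such $C\epsilon$ is less than $\delta$.

Fix $Z=\zeta(\rho)\nu$, with $\zeta$ smooth, even and supported in $\{r\le\frac32\}$, such that $\langle\nu^i,Z^k\rangle=\delta^{ik}$. Put $U^\flat=U-\langle U,Z\rangle\cdot\nu$.

### 2.2. Coercivity and local energy decay for the product catenoid

Let $m=\frac{n-1}2$. On functions $r^{-m}v(\rho)Y_l(\omega)$, with $Y_l$ a spherical harmonic of degree $l$, the operator $-\underline H$ acts as
$$H_l=-\partial_\rho^2+q_l,\qquad q_l=(l+m)(l+m-1)r^{-2}-m(3m+1)r^{-2n}.$$
With $D=\partial_\rho+mr'/r$ we have $H_1=D^*D$ and
$$\tilde H:=DD^*=-\partial_\rho^2+m(m-1)r^{-2}+m(m+1)r^{-2n}.$$
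Each of these potentials is even and equals $\alpha(\alpha-1)\rho^{-2}+O(|\rho|^{-3})$ for some $\alpha\ge1$. Zero energy solutions therefore behave like $\rho^\alpha$ or $\rho^{1-\alpha}$ at $+\infty$.

*Every nonzero even or odd zero energy solution grows like $|\rho|^\alpha$, except the multiples of $r^{-m}$ for $H_1$.* Indeed:

- For $l=0$, the Jacobi fields $r'$ and $zr'-r^{2-n}$ have nonzero limits.
- For $l=1$, the odd solution is independent of the decaying solution $r^{-m}$.
- For $l\ge2$, a decaying solution would lie in $L^2$, contradicting $H_l>D^*D$.
- For $\tilde H$ the potential is positive, so the absolute value of the solution is convex and unbounded.

**Lemma 2.1.** *Let $Q(U)=\int|\bar\nabla U|^2-V_0U^2$. If $U\in C_c^\infty(\underline{\mathcal C})$ and $\langle U,Z\rangle=0$, then*
$$Q(U)+2\mu^2\langle U,\varphi\rangle^2\gtrsim_n\|\bar\nabla U\|^2+\|U/r\|^2.$$

*Proof.* Hardy's inequality gives $\|U/r\|\lesssim\|\bar\nabla U\|$. The form on the left is nonnegative and is a compact perturbation of the $\dot H^1$ norm. If the estimate failed, the form would have a null vector $U\ne0$ in $\dot H^1$ with $\langle U,Z\rangle=0$. Then $\underline HU=2\mu^2\langle U,\varphi\rangle\varphi$. Pairing with $\varphi$ gives $\langle U,\varphi\rangle=0$, so $\underline HU=0$. By the list above $U$ is a combination of the $\nu^i$, hence zero. ∎

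Let $\psi_\pm(\rho,\lambda)$ be the real even and odd solutions of $H_l\psi=\lambda^2\psi$ with $\psi^2+\lambda^{-2}\psi'^2\to1$ at infinity. Since $q_l\in L^1$, they diagonalize the continuous part of $H_l$, with Plancherel measure $\pi^{-1}d\lambda$ on $(0,\infty)$ [Te, Ch. 9]. The operation $\flat$ acts on each mode, and is the identity unless $l=1$.

**Lemma 2.2.** *For each $l$, we have $|\psi_\pm|\lesssim_l1$ and $|\psi_\pm^\flat|\lesssim_l\langle\rho\rangle\min(1,\lambda)$.*

*Proof.* Consider first an operator and a parity for which the zero energy solution $v_0$ grows. We claim that
$$|\psi|+\lambda^{-1}|\psi'|+(\lambda\langle\rho\rangle)^{-1}|\psi|\lesssim1.\tag{2.1}$$
The logarithmic derivative of $\psi'^2+\lambda^2\psi^2$ is at most $|q|/\lambda$ in size. This proves (2.1) when $\lambda\gtrsim1$. It also proves it for small $\lambda$ and $\rho\ge\theta/\lambda$, for any fixed $\theta>0$.

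On $[0,\theta/\lambda]$ write $\psi=c_\lambda v_\lambda$, where $v_\lambda$ has the same data at $0$ as $v_0$. The zero energy Volterra kernel is $O(\langle\rho\rangle^\alpha\langle\rho'\rangle^{1-\alpha})$ for $0\le\rho'\le\rho$. For small $\theta$, iteration gives
$$|v_\lambda-v_0|+\langle\rho\rangle|v_\lambda'-v_0'|\lesssim\lambda^2\langle\rho\rangle^{2+\alpha}.$$
Evaluating at $\rho=\theta/\lambda$ gives $|c_\lambda|\lesssim\lambda^\alpha$. Since $\alpha\ge1$, (2.1) follows.

In the remaining case $l=1$, $\psi_+=\pm\lambda^{-1}D^*\tilde\psi_-$, where $\tilde\psi_-$ is the odd solution for $\tilde H$. So $|\psi_+|\lesssim1$ by (2.1). Integrating $D\psi_+=\pm\lambda\tilde\psi_-$ gives $|\psi_+-\psi_+(0)r^{-m}|\lesssim\lambda\langle\rho\rangle$. Since $\flat$ annihilates $r^{-m}$, the lemma follows. ∎

**Proposition 2.3.** *Let $\tau\ge2$ and $|I|\le\tau$. Suppose $P_0U=a(t)\cdot\nu+F_1+F_2$ on $I\times\underline{\mathcal C}$, where $U$ and $F_2$ are smooth and supported in $\{r\le\tau\}$. Then*
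$$\begin{aligned}&\|r^{-3/2}U^\flat\|_{L^2(I\times\{r\le\tau\})}+\|\langle\partial_tU^\flat,\nu\rangle\|_{L^2(I)}\\&\quad\lesssim(\log\tau)^2\Big(\sup_I\|\nabla U^\flat\|+\|F_1\|_{L^1L^2}+\|r^{3/2}F_2\|_{L^2L^2}+\|\langle U,\varphi\rangle\|_{L^2}\Big)\\&\qquad+\|r^{3/2}F_2\|_{L^2L^2}^{1/2}\|r^{-3/2}\nabla^{\le1}U^\flat\|_{L^2L^2}^{1/2}.\end{aligned}$$

*Proof. Large $l$.* Let $k=\arctan\rho$, and multiply the equation of a mode $v$ by $kv_\rho+\frac12k'v$. The bulk term is
$$k'v_\rho^2-\tfrac12kq_l'v^2-\tfrac14k'''v^2.$$
For large $l$ we have $-kq_l'\gtrsim l^2\rho^2\langle\rho\rangle^{-5}$. Also $|k'''|\lesssim\langle\rho\rangle^{-4}$, and for every $\theta>0$,
$$\int\langle\rho\rangle^{-3}v^2\le\theta\int k'v_\rho^2+C_\theta\int\rho^2\langle\rho\rangle^{-5}v^2.$$
So the bulk controls $\langle\rho\rangle^{-3}v^2$, uniformly for $l\ge l_0$ with some $l_0\ge2$. Sum over these modes. By Hardy's inequality and Cauchy–Schwarz, the boundary and source terms are bounded by the square of the right side.

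*The modes $l<l_0$.* Let $U_c$ be the projection of $U$ onto the continuous spectrum. The term $a\cdot\nu$ does not enter its equation. Moreover,
$$U^\flat=U_c^\flat+\langle U,\varphi\rangle\varphi,\qquad\langle U^\flat,\nu\rangle=-\|\nu^1\|^2\langle U_c,Z\rangle,$$
and $\|\partial_tU_c\|^2+Q(U_c)\lesssim\|\nabla U^\flat\|^2$.

For a homogeneous solution, use Plancherel's theorem in $t$ and Lemma 2.2. For each mode $v_c$ of $U_c$, this bounds $\langle\rho\rangle^{-1}\|v_c^\flat(\cdot,\rho)\|_{L^2_t}$ by the energy norm, uniformly in $\rho$. It also bounds $\|\partial_t\langle U_c,Z\rangle\|_{L^2_t}$. Duhamel's formula and Minkowski's inequality then handle $F_1$.

The contribution of $F_2$ to $v_c^\flat$ is a convolution in time with
$$1_{[0,\tau]}(t)\,\frac1\pi\sum_\pm\int_0^\infty\frac{\sin t\lambda}{\lambda}\,\psi_\pm^\flat(\rho,\lambda)\psi_\pm(\rho',\lambda)\,d\lambda.$$
Without the cutoff, the Fourier transform of this kernel is $O(\langle\rho\rangle\langle\lambda\rangle^{-1})$. The transform of $1_{[0,\tau]}$ is $O(\min(\tau,|\lambda|^{-1}))$. So the transform of the full kernel is $O(\langle\rho\rangle\log\tau)$. The kernel for $\partial_t\langle U_c,Z\rangle$ is treated in the same way, because the pairing of $\psi_\pm$ with the smooth function $Z$ is $O(\langle\lambda\rangle^{-2})$.

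Finally, each mode of $F_2$ satisfies $\int\|r^mF_2(\cdot,\rho')\|_{L^2_t}d\rho'\lesssim\|r^{3/2}F_2\|_{L^2L^2}$, and $\int_{r\le\tau}\langle\rho\rangle^{-1}d\rho\lesssim\log\tau$. ∎

## 3. The profile, the source term, and the equations of motion

### 3.1. Geometry of the modulated profile

In this section we assume that
$$|w_j|\lesssim\tau^{-9/10},\qquad\mathsf w:=\sum_j\Big(|w_j|+\tau\sum_{i=1}^{K+3}|w_j^{(i)}|\Big)\lesssim\tau^{-2/5}.\tag{3.1}$$
Then $|\Lambda_j-I|\lesssim\tau_0^{-9/10}$, and $\Theta$ is a diffeomorphism onto its image. Put
$$a=\dot w+w/t,\qquad\Psi=\chi_1\nu,\qquad V=\operatorname{tr}(A^2)-(\operatorname{tr}A)^2,\qquad P=\Box_g+V.$$

**Lemma 3.1.** *The following hold, with $0\le i\le K+1$.*

*(a) $\mathcal Q$ is covered by unit size charts in which $g$, $T$ and $d\tau$ have bounded derivatives up to order $K+2$. We have $|\nabla T|+|\nabla\mathbf n|\lesssim\tau^{-1}+R^{-n}$, and $\Sigma_\tau$ has curvature $O(\tau^{-2}+R^{-2n})$. Both $T-\mathbf n$ and $\nabla\tau+\mathbf n$ are $O(c)$, and on $\Gamma_j$ they are $O(r/t+|w|)$.*

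*(b) The tensor $\mathsf W=\mathcal L_Sg^{-1}+2g^{-1}$ satisfies $|\mathsf W|\lesssim R^{-4}+\mathsf w$ and $|\nabla\mathsf W|\lesssim R^{-4}+\mathsf w/\tau+\tau\sum_j|\ddot w_j|$.*

*(c) $\mathcal L_Tg\ge-O(c)/\tau$ as a quadratic form, $|\mathcal L_Tg|\le C(n)/\tau$, and $|\nabla^i\mathcal L_Tg|\lesssim\tau^{-1}$.*

*(d) $A$ is supported in $\bigcup_j\{r_j\le2ct_j\}$, with $|\nabla^iA|\lesssim R^{-n}$ and $|\nabla^i\mathcal L_SA|+\tau|\nabla^i\mathcal L_TA|\lesssim R^{-n}+\mathsf wR^{1-n}$.*

*(e) On $\Gamma_j$, with $w^\top$ the part of $w$ tangent to $\underline{\mathcal C}$,*
$$\begin{aligned}(P-P_0)u={}&2w^\top\!\cdot\bar\nabla\partial_tu+O\big(|w|^2+|w|r/t+\tau^{-4}\big)|\nabla^2u|\\&+O\big(|w|^2+|\dot w|+|w|/t+\tau^{-4}\big)\big(|\nabla u|+R^{-1}|u|\big).\end{aligned}$$

*(f) On $\Gamma_j$, $-\operatorname{tr}A=a\cdot\Psi+\mathcal R$. For $r\ge ct$ we have $|\mathcal R|\lesssim\tau^{-n}$ and $|S\mathcal R|\lesssim\tau^{-n}+\tau^{2-n}|\ddot w|$. For $r\le ct$,*
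$$|\mathcal R|\lesssim(|w|+|\dot w|)|w|r^{1-n},\qquad|S\mathcal R|\lesssim(|w|+|\dot w|)\mathsf w\,r^{1-n},$$
*and the part of $\mathcal R$ that is odd in $y$ is $O\big((|w|+|\dot w|)|w|^2r^{1-n}\big)$.*

*Proof.* We compute in three zones.

*The zone $r\le ct$.* The embedding is $(\Lambda(t)(te+y),z)$. Its $t$-derivative is $\Lambda(\ell_0e+w)$, where $\ell_0=1+w\cdot y/t$. Hence
$$g=-\ell_0^2dt^2+|dy+w\,dt|^2+dz^2,\qquad g^{-1}=-\ell^{-2}\mathsf D\otimes\mathsf D+\underline g^{-1},\tag{3.2}$$
where $\mathsf D=\partial_t-w^\top$ and $\ell^2=\ell_0^2-(w\cdot\nu)^2$. The normal is $\frac{\ell_0}{\ell}\big(\Lambda(\nu+\ell_0^{-1}(w\cdot\nu)e),r'\big)$. With $\underline A$ the second fundamental form of $\underline{\mathcal C}$,
$$A_{ab}=\frac{\ell_0}{\ell}\underline A_{ab},\qquad A_{ta}=-\frac{w\cdot\nu}{\ell\, t}\,\partial_a(w\cdot y),$$
$$A_{tt}=\frac{\ell_0}{\ell}\Big(\dot w+\frac{\ell_0w}t\Big)\cdot\nu-\frac{w\cdot\nu}{\ell}\Big(\partial_t\ell_0+\frac{|w|^2}t\Big).$$
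Thus $-\operatorname{tr}A=\ell^{-2}A(\mathsf D,\mathsf D)$, whose linear part in $(w,\dot w)$ is $a\cdot\nu$. Also $V=V_0+O(|w|^2r^{-2n})$. The formulas are invariant under $(y,w)\mapsto(-y,-w)$, so the terms of $\mathcal R$ quadratic in $(w,\dot w)$ are even in $y$.

Since $\underline{\mathcal C}$ is minimal, $w^\top$ is divergence free. Therefore
$$\Box_gu=-\ell^{-1}\mathsf D(\ell^{-1}\mathsf Du)+\ell^{-1}\operatorname{div}_{\underline g}(\ell\bar\nabla u).$$
For $w=0$ we have
$$\mathcal L_Sg=-2dt^2+2f'd\rho^2+2frr'g_{\mathbb S^{n-1}}=2g+O(r^{2-2n}).\tag{3.3}$$

*The zone $ct\le r\le3ct$.* The profile is the graph of $\pm(h-\chi_1G)$ over the flat metric $-\ell_0^2dt^2+|dy+w\,dt|^2$. The $k$-th derivatives of $\chi_1G$ are $O(t^{2-n-k})$. So $g$ differs from (3.2) by $O(t^{2-2n})$, with derivatives. The components of $t^nA$ are smooth bounded functions of $(y/t,1/t,w,t\dot w)$.

*Outside the $\Gamma_j$.* Here $A=0$ and $g=\Theta^*\eta$. The Cartesian components of $g$ are smooth functions of $X/\tau$, $\Lambda_j(\tau)$ and $w_j(\tau)$. They reduce to $\eta$ outside the cones $\{r_j\le4ct_j\}$, and also when $\Lambda_j=I$ and $w_j=0$. Moreover $S\Lambda_j=O(|w_j|)$.

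On the support of $\chi_{3,j}$ we have $t_j-s=O(c^2s)$, so $d\tau=ds+O(c)$. All the upper bounds now follow by differentiating these expressions and using (3.1). For the lower bound in (c), note that
$$\tau\mathcal L_Tg=\mathcal L_Sg-d\tau\otimes g(T,\cdot)-g(T,\cdot)\otimes d\tau=\mathcal L_Sg+2d\tau^2+O(c).$$
In the first zone this is at least $-O(c)$ by (3.3), because $f'\ge0$ and $fr'\ge0$. In the other zones it equals $2(g+\mathbf n\otimes\mathbf n)+O(c)$. ∎

**Lemma 3.2.** *For a function $u$ and a tensor $v$, compactly supported on the leaves,*
$$\|\nabla^2u\|\lesssim\|\Box_gu\|+\|\nabla Tu\|+\|(\tau^{-1}+R^{-n})\nabla u\|,\tag{3.4}$$
$$\|v\|_{L^\infty}\lesssim\sum_{i=1}^n\|\nabla^iv\|+\|(\tau^{-1}+R^{-n})v\|.\tag{3.5}$$

*Proof.* By Lemma 3.1(a), the right side of (3.4) controls $\nabla^2u(T,\cdot)$. It also controls the Laplacian of $u$ along the leaf, up to an error $O(c)\|\nabla^2u\|$. Bochner's formula on the leaf then gives (3.4).

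For (3.5), cut off between $R=2$ and $R=3$. The outer part of $\Sigma_\tau$ is uniformly bi-Lipschitz to a subset of two hyperbolic spaces of radius $\tau$. There $\dot H^1\subset L^{2n/(n-2)}$, uniformly in $\tau$. Apply this to $|v|$, and then use the Sobolev embedding on unit balls. ∎

### 3.2. The equations for $\phi$ and $S\phi$

The area element of $\Theta+\phi\mathbf N$, relative to that of $g$, is
$$\mathscr L=\det(I-\phi A)\sqrt{1+g\big((I-\phi A)^{-1}\nabla\phi,(I-\phi A)^{-1}\nabla\phi\big)}.$$
Write a subscript $p$ for derivatives with respect to $d\phi$. The HVMC equation is
$$\operatorname{div}_g\mathscr L_p-\mathscr L_\phi=0.\tag{3.6}$$
Expanding in $\phi$ gives
$$P\phi=\sum_ja_j\cdot\Psi_j+\mathcal R+\mathcal N.\tag{3.7}$$
Since $\mathscr L$ is even in $\nabla\phi$, the nonlinearity $\mathcal N$ is a sum of contractions of
$$A\phi\nabla^2\phi,\qquad A\nabla\phi\nabla\phi,\qquad\nabla A\,\phi\nabla\phi,\qquad A^3\phi^2,\qquad\nabla\phi\nabla\phi\nabla^2\phi,$$
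with coefficients smooth in $(\phi A,\nabla\phi)$. Write $|u|_*=|\nabla u|+|\nabla^2u|$. If $R^{-1}|\phi|+|\phi|_*$ is small, Lemma 3.1 gives
$$|\mathcal N|\lesssim R^{-3}|\nabla^{\le2}\phi|^2+|\nabla\phi|^2|\nabla^2\phi|,\tag{3.8}$$
$$|S\mathcal N|\lesssim(R^{-3}+\mathsf wR^{-2})|\nabla^{\le2}\phi|^2+R^{-3}|\nabla^{\le2}\phi||\nabla^{\le2}S\phi|+|\phi|_*^2\big(|\phi|_*+|S\phi|_*\big).\tag{3.9}$$

For any vector fields $Y,Y'$ we have
$$Y\operatorname{div}Y'=\operatorname{div}\mathcal L_YY'+Y'\operatorname{div}Y.\tag{3.10}$$
Taking $Y=S$ and $Y'=\nabla\phi$ gives
$$PS\phi=(S+2)P\phi-\operatorname{div}(\mathsf W\,d\phi)+\tfrac12g(\nabla\phi,\nabla\operatorname{tr}\mathsf W)-(SV+2V)\phi.\tag{3.11}$$

## 4. Main decomposition and the modulation parameters

At each neck define
$$\beta[u]=\langle u,Z\rangle,\qquad p[u]=\langle\partial_tu,\Psi\rangle,\qquad b[u]=\langle\chi_2u,\varphi\rangle,\qquad M=\langle\Psi^1,\Psi^1\rangle.$$
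Then $M=\|\nu^1\|^2+O(t^{-1})$ and $\dot M=O(t^{-2})$. Put
$$\tilde u=u-\sum_j\beta_j[u]\cdot\Psi_j.$$
When the argument is omitted, $u=\phi$. Since $S=t\partial_t$ on the support of $Z$, we have $\beta[S\phi]=t\dot\beta$.

### 4.1. Determination of $w$

Let $L=L(t)=t^{1/20}$ and $\tau_{k+1}=\tau_k+L(\tau_k)$. Set $w=0$ for $t\le\tau_0$. On $[\tau_k,\tau_{k+1}]$ define
$$a(t)=-\frac{d^2}{dt^2}\Big[\chi\Big(\frac{t-\tau_k}{L(\tau_k)}\Big)\big(\beta(\tau_k)+(t-\tau_k)\dot\beta(\tau_k)\big)\Big],\qquad tw(t)=\int_{\tau_0}^tt'a(t')\,dt'.\tag{4.1}$$
The function $a$ is smooth, since it vanishes near each $\tau_k$.

Put $\mathfrak f=a+\ddot\beta$. On $[\tau_k,\tau_{k+1}]$, $\beta$ equals the bracket in (4.1) plus $\int_{\tau_k}^t(t-t')\mathfrak f(t')\,dt'$. The bracket vanishes near $\tau_{k+1}$. Since $|\beta(\tau_0)|+|\dot\beta(\tau_0)|\lesssim\tau_0^{-3}$, we obtain for each $i\geq0$
$$L^{-1}|\beta|+|\dot\beta|+L^{1+i}|a^{(i)}|\lesssim_i\int_{\max(\tau_0,t-2L)}^t|\mathfrak f|+t^{-3}.\tag{4.2}$$

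### 4.2. Local existence

On each interval $[\tau_k,\tau_{k+1}]$ the profile is determined by the past. So (3.6) is a quasilinear wave equation with given smooth coefficients, and the standard local theory applies. The solution is smooth, has compact support on each leaf, and depends continuously on $\sigma$ and the $e_j$. It continues as long as (3.1) holds, $\|\phi\|_{K+1}$ stays bounded, and $R^{-1}\phi$ and $\nabla\phi$ stay small.

We also solve backward for one unit of time. The source $\mathcal R$ has size $\tau_0^{-n/2}$ in $H^K$ there, so
$$\|\phi\|_{K+1}\lesssim\tau_0^{-3/2}\quad\text{on }[\tau_0-1,\tau_0].\tag{4.3}$$

### 4.3. The unstable modes

On $\Gamma_j$ write (3.7) as
$$P_0\phi=a\cdot\Psi+\mathcal G,\qquad\mathcal G=\mathcal R+\mathcal N-(P-P_0)\phi.\tag{4.4}$$
Since $\langle\Psi,\varphi\rangle=0$, we have $\ddot b=\mu^2b+\mathfrak g$ with $\mathfrak g=-\langle\chi_2\mathcal G+[P_0,\chi_2]\phi,\varphi\rangle$. We use $B=\ddot b+\mu\dot b$ as the shooting variable. By (1.1) and (4.3),
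$$\dot B=\mu B+\dot{\mathfrak g},\qquad B_j(\tau_0)=\mu^2\sigma_j+O(\tau_0^{-3}),\qquad\dot b(\tau_0)=O(\tau_0^{-3}).\tag{4.5}$$

## 5. The bootstrap argument and the proof of the main theorem

Define
$$\|u\|_E=\|\tilde u\|_1+\sum_j|\dot\beta_j[u]|,\qquad\|u\|_{LE}=\|R^{-3/2}\tilde u\|_{L^2L^2}+\sum_j\|p_j[u]-M\dot\beta_j[u]\|_{L^2}.$$
For $\tau\in[\tau_0,\tau_f]$ and every neck, the *trapping assumption* is
$$|B|\le\tau^{-9/4},\tag{5.1}$$
and the *bootstrap assumptions* are
$$\|\phi\|_E\le\tau^{-\frac12+2\epsilon},\qquad\|\phi\|_{LE}\le\tau^{-\frac12+3\epsilon},\tag{5.2}$$
$$\|S\phi\|_E\le\tau^{-\frac12+20\epsilon},\qquad\|S\phi\|_{LE}\le\tau^{-\frac12+31\epsilon},\tag{5.3}$$
$$\|w\|_{L^2}\le\tau^{-\frac12+9\epsilon},\qquad\|\mathfrak f\|_{L^2}\le\tau^{-\frac32+32\epsilon},\tag{5.4}$$
$$\|\phi\|_{K+1}\le\tau^{C_0}.\tag{5.5}$$
By (4.3), the bounds (5.2)–(5.5) hold strictly at $\tau_0$.

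**Proposition 5.1.** *Suppose (5.1)–(5.5) hold on $[\tau_0,\tau_f]$. Then (5.2)–(5.5) hold with their right sides halved. Moreover $|\dot{\mathfrak g}|\lesssim\tau^{-\frac{12}5+}$, and*
$$\|\nabla\phi\|+\|\phi\|_{L^\infty}\lesssim\tau^{-\frac12+},\qquad\|\nabla\phi\|_{L^\infty}+\|\nabla^2\phi\|_{L^\infty}+|w|\lesssim\tau^{-1+}.$$

*Proof of Theorem 1.2.* Let $\tau_{\rm ex}\in[\tau_0,\infty]$ be the first time at which $\max_j|B_j|\ge\tau^{-9/4}$. By Proposition 5.1 and continuity, the solution exists and obeys (5.2)–(5.5) up to $\tau_{\rm ex}$.

Suppose $\max_j|B_j|=\tau^{-9/4}$ at that time. For an index attaining the maximum, (4.5) and the bound on $\dot{\mathfrak g}$ give $\frac d{d\tau}(\tau^{9/2}B_j^2)>0$. So the exit is transversal, and $\tau_{\rm ex}$ is a continuous function of the parameters with values in $[\tau_0,\infty]$.

Fix $\tau_f<\infty$ and put $\tau^\sharp=\min(\tau_{\rm ex},\tau_f)$. The map $\sigma\mapsto(B_j(\tau^\sharp))_j$ is continuous on $[-\tau_0^{-2},\tau_0^{-2}]^N$. On the face $\sigma_j=\pm\tau_0^{-2}$, (4.5) gives $\tau^\sharp=\tau_0$ and $\pm B_j>0$. By the Poincaré–Miranda theorem the map has a zero, and at this zero $\tau_{\rm ex}>\tau_f$.

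Let $\tau_f\to\infty$ and take a limit point of these zeros. It has $\tau_{\rm ex}=\infty$. The decay estimates follow from Proposition 5.1 and $|\dot\Lambda_j|\lesssim\tau^{-2+}$. The graph is embedded and timelike because $\phi$ is uniformly small in $C^1$. This proves (a).

For (b), let $(e_j)_j$ also vary, in a small coordinate cube centered at $(e_j^+)_j$. Append the components $\Lambda_j(\tau^\sharp)e_j-e_j^+$ to the map. They equal $e_j-e_j^++O(\tau_0^{-1+})$, so they have the required signs on the new faces. At a zero, $|\Lambda_j(\tau)e_j-e_j^+|\lesssim\tau^{-1+}$ for $\tau\le\tau_f$. This bound passes to the limit. ∎

*Proof of Theorem 1.1.* Take the solution from Theorem 1.2(b). By finite speed of propagation it coincides with $\{z=\pm h\}$ outside the causal future of a compact subset of $\Sigma_{\tau_0}$. Choose $t_*$ larger than $X^0$ on that set, and extend the solution by the two hyperplanes to all of $\{X^0>t_*\}$.

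On the causal future of that set, $\tau\to\infty$ as $X^0\to\infty$. Also $\dot\gamma_j=\Lambda_j(e_j+w_j)\to e_j^+$, and the derivatives of $w_j$ tend to zero by (6.2) below. The convergence statements now follow from the decay of $\phi$. ∎

From now on we assume (5.1)–(5.5).

## 6. Consequences of the bootstrap assumptions

### 6.1. The parameters

By (4.2) and (5.4), for $i\le K+3$,
$$\begin{aligned}L^{-2}\|\beta\|_{L^2}+L^{-1}\|\dot\beta\|_{L^2}+\|\ddot\beta\|_{L^2}+L^i\|a^{(i)}\|_{L^2}&\lesssim\tau^{-\frac32+32\epsilon},\\ L^{-2}|\beta|+L^{-1}|\dot\beta|+|a^{(i)}|&\lesssim\tau^{-\frac32+}.\end{aligned}\tag{6.1}$$
From (4.1) and $\dot w=a-w/t$ we get, for $1\le i\le K+3$,
$$|w|\lesssim\tau^{-1+},\qquad|w^{(i)}|+\|w^{(i)}\|_{L^2}\lesssim\tau^{-\frac32+},\qquad\|\ddot w\|_{L^2}\lesssim L^{-1}\tau^{-\frac32+}.\tag{6.2}$$
In particular (3.1) holds, and $\|\mathsf w\|_{L^2}\lesssim\tau^{-\frac12+}$. For both $u=\phi$ and $u=S\phi$ it follows that
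$$|\beta[u]|+\|\beta[u]\|_{L^2}\lesssim L\tau^{-\frac12+},\qquad\|\dot\beta[u]\|_{L^2}+\|p[u]\|_{L^2}\lesssim\tau^{-\frac12+32\epsilon}.\tag{6.3}$$

### 6.2. Interpolation

On the slab between $\Sigma_{\tau-1}$ and $\Sigma_\tau$, the spacetime Sobolev norms satisfy
$$\|v\|_{H^i}\lesssim\|v\|_{L^2}^{1-i/J}\|v\|_{H^J}^{i/J},\qquad\|\nabla^iv\|_{L^2(\Sigma_\tau)}^2\lesssim\|v\|_{H^i}\|v\|_{H^{i+1}}.\tag{6.4}$$
The same holds with the slowly varying weight $R^{-3/2}$. For the first slab we use (4.3).

Interpolate against (5.5). By the choice of $K$, adding up to $n+5$ derivatives to any of the low order bounds below costs at most a factor $\tau^\epsilon$. With (6.1) and (6.3) we obtain, for $1\le k\le n+5$,
$$\|\phi\|_k\lesssim\tau^{-\frac12+3\epsilon},\qquad\|R^{-3/2}\nabla^{\le k}\phi\|_{L^2L^2}\lesssim\tau^{-\frac12+4\epsilon},\tag{6.5}$$
$$\|\widetilde{S\phi}\|_k\lesssim\tau^{-\frac12+21\epsilon},\qquad\|R^{-3/2}\nabla^{\le k}\widetilde{S\phi}\|_{L^2L^2}\lesssim\tau^{-\frac12+32\epsilon},\tag{6.6}$$
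$$\|S\phi\|_k+\|R^{-3/2}\nabla^{\le k}S\phi\|_{L^2L^2}\lesssim L\tau^{-\frac12+},\qquad\|T\phi\|_k\lesssim\tau^{-7/5}.\tag{6.7}$$

### 6.3. Improved decay at fixed time

Since $|SR|\lesssim R$,
$$\Big|\tau\frac d{d\tau}\int_{\Sigma_\tau}R^{-3}\tilde\phi^2\Big|\lesssim\int_{\Sigma_\tau}R^{-3}\big(\tilde\phi^2+|\tilde\phi||S\tilde\phi|\big),\qquad S\tilde\phi=\widetilde{S\phi}-\sum_j\beta_j\cdot S\Psi_j.$$
Average over $I_\tau$, or integrate from $\tau_0$ if $\tau\le2\tau_0$. By (5.2) and (5.3), $\|R^{-3/2}\phi\|\lesssim\tau^{-1+17\epsilon}$. By interpolation,
$$\|R^{-3/2}\nabla^{\le n+5}\phi\|\lesssim\tau^{-1+18\epsilon}.\tag{6.8}$$
Now (3.7) and (3.8) give $\|\Box_g\phi\|\lesssim\tau^{-1+}$. Apply (3.4), interpolate once more, and use (3.5). This gives
$$\|\nabla^2\phi\|_{L^2\cap L^\infty}+\|\nabla\phi\|_{L^\infty}+\|R^{-3/2}\phi\|_{L^\infty}\lesssim\tau^{-1+},\qquad\|\phi\|_{L^\infty}\lesssim\tau^{-\frac12+}.\tag{6.9}$$
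Together with (6.2) and (6.5), this proves the decay estimates for $\phi$ and $w$ in Proposition 5.1.

### 6.4. The source terms

**Lemma 6.1.** *For $u=\phi$ and $u=S\phi$ we have $Pu=\sum_j\mathsf a_j\cdot\Psi_j+F_1+F_2$, where*
$$\|\mathsf a\|_{L^2}\lesssim L^{-1}\tau^{-\frac12+},\qquad\|F_1\|_{L^1L^2}\lesssim\tau^{-\frac12},\qquad\|R^{3/2}F_2\|_{L^2L^2}\lesssim\tau^{-\frac12+4\epsilon}.$$
*For $u=\phi$ one can take $\mathsf a=0$ and $F_2=0$.*

*Proof.* The norms in this proof are $L^1L^2$ norms. The function $R^{1-n}$ is bounded in $L^2(\Gamma_j\cap\Sigma_\tau)$, uniformly in $\tau$.

Consider (3.7). By (6.1), $a\cdot\Psi$ has norm $\lesssim\tau^{-1+}$. By Lemma 3.1(f) and (6.2), $\mathcal R$ and $S\mathcal R$ have norm
$$\lesssim\tau^{1-\frac n2}+\tau^{\frac{5-n}2}\|\ddot w\|_{L^2}+\tau^{-1+}\lesssim\tau^{-\frac12}.$$
By (3.8), (6.8) and (6.9), $\mathcal N$ has norm $\lesssim\tau^{-1+}$. This settles $u=\phi$.

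For $u=S\phi$ use (3.11). The term $(S+2)(a\cdot\Psi)$ equals $t\dot a\cdot\Psi+O(|a|R^{1-n})$. Take $\mathsf a=t\dot a$, which obeys the stated bound by (6.1), and put the remainder in $F_1$. By (6.7)–(6.9) and $R\le\tau$, the three terms in (3.9) have norms $\lesssim\tau^{-1+}$, $L\tau^{-1+}$ and $L\tau^{-\frac32+}$.

The last three terms of (3.11) are bounded by
$$R^{-4}|\nabla^{\le2}\phi|+\mathsf w|\nabla^2\phi|+\big(\mathsf w/\tau+\tau|\ddot w|\big)|\nabla\phi|.$$
The first part is $F_2$, and is estimated by (6.5). The other two have norms $\lesssim\tau^{-1+}$ and $L^{-1}\tau^{-\frac12+}$. ∎

## 7. Analysis of the modulation equations

### 7.1. The unstable modes

For $r\le ct$, $\mathcal G$ is a smooth function of $(t,\rho,\omega)$ and of the variables $w,\dot w,\ddot w,\partial^{\le2}\phi$. It vanishes to second order in these variables. By the formulas of Section 3.1, its coefficients grow at most polynomially in $r$, and gain $t^{-1}$ when differentiated in $t$.

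By (6.2) and (6.9), each variable is $O(r^2\tau^{-1+})$. Since $\partial_t=T-t^{-1}f\partial_\rho$, its $t$-derivative is $O(r^2\tau^{-7/5})$ by (6.2), (6.5) and (6.7). The region $r\ge ct$ contributes exponentially small terms to $\mathfrak g$. Hence
$$|\mathfrak g|\lesssim\tau^{-2+},\qquad|\dot{\mathfrak g}|\lesssim\tau^{-\frac{12}5+}.$$

Integrating $\ddot b+\mu\dot b=B$ with (5.1) and (4.5) gives $|\dot b|\lesssim\tau^{-9/4}$. Then $\mu^2b=B-\mu\dot b-\mathfrak g=O(\tau^{-2+})$. Also $b[S\phi]=t\dot b+O(\|R^{-3/2}\nabla^{\le1}\phi\|)$. Therefore
$$|b[\phi]|+|b[S\phi]|\lesssim\tau^{-1+},\qquad\|b[\phi]\|_{L^2}\lesssim\tau^{-1},\qquad\|b[S\phi]\|_{L^2}\lesssim\tau^{-\frac12+4\epsilon}.\tag{7.1}$$

### 7.2. The momentum balance

Pairing (4.4) with $\Psi$ gives
$$Ma=-\dot p+\mathfrak F,\qquad\mathfrak F=\langle\partial_t\phi,\partial_t\Psi\rangle+\langle\phi,\underline H\Psi\rangle-\langle\mathcal G,\Psi\rangle.\tag{7.2}$$
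We claim that
$$|\mathfrak F|\lesssim\tau^{-2+2\epsilon}+\|R^{-3/2}\nabla^{\le2}\phi\|^2+\tau^{-2/5}|\dot w|.\tag{7.3}$$

- The first two terms of $\mathfrak F$ are supported where $r\simeq\tau$. They are $O(\tau^{-n/2}\|\phi\|_1)=O(\tau^{-2+2\epsilon})$.
- Since $\Psi$ is odd in $y$, Lemma 3.1(f) gives $|\langle\mathcal R,\Psi\rangle|\lesssim\tau^{1-n}+\tau^{-3+}$.
- The quadratic part of $\mathcal N$ gives the middle term of (7.3). The cubic part contributes at most $\|R^{-2}\nabla\phi\|\|\nabla\phi\|_{L^\infty}\|\nabla^2\phi\|\lesssim\tau^{-3+}$.
- In the leading term of Lemma 3.1(e), move $\bar\nabla$ onto $\Psi$. The result is bounded by $|w|\|R^{-1}\partial_t\phi\|\lesssim|w|(\|T\phi\|_1+\tau^{-1}\|\phi\|_1)\lesssim\tau^{-\frac{12}5+}$.
- Since $\|r\Psi\|\lesssim\tau^{1/2}$, the other terms of Lemma 3.1(e) contribute $\lesssim\tau^{-\frac52+}+|\dot w|\|\phi\|_1$.

This proves (7.3). By (6.2), (6.5) and (6.8),
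$$\|\mathfrak F\|_{L^1}\lesssim\tau^{-1+8\epsilon},\qquad\|\mathfrak F\|_{L^2}\lesssim\tau^{-\frac32+22\epsilon}.$$

### 7.3. Improvement of (5.4)

Insert (7.2) in (4.1) and integrate by parts:
$$tw=-\Big[\frac{tp}M\Big]_{\tau_0}^t+\int_{\tau_0}^t\Big(p\,\frac d{dt'}\frac{t'}M+\frac{t'\mathfrak F}M\Big)dt'.$$
By (5.2) and (6.1), $\|p\|_{L^2}\lesssim\tau^{-\frac12+3\epsilon}$. Summing over dyadic intervals gives $|w|\lesssim|p|+\tau^{-1+8\epsilon}$. Hence $\|w\|_{L^2}\lesssim\tau^{-\frac12+8\epsilon}$.

Next we use the identities $S\partial_t\phi=\partial_tS\phi-\partial_t\phi$, $S\Psi=(1-n)\Psi$ for $r\ge2$, and $\operatorname{div}_{\underline g}(f\partial_\rho)=n+O(r^{2-2n})$. They give
$$t\dot p=\int\Big(S(\partial_t\phi\,\Psi)+\partial_t\phi\,\Psi\operatorname{div}_{\underline g}(f\partial_\rho)\Big)=p[S\phi]+O(\|R^{-3/2}\nabla\phi\|).$$
Since $t\ddot\beta=\dot\beta[S\phi]-\dot\beta$, equation (7.2) becomes
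$$tM\mathfrak f=-\big(p[S\phi]-M\dot\beta[S\phi]\big)+t\mathfrak F+O(\|R^{-3/2}\nabla\phi\|).$$
By (5.3), $\|\mathfrak f\|_{L^2}\lesssim\tau^{-\frac32+31\epsilon}$. Both bounds gain a factor $\tau^{-\epsilon}$ over (5.4), and so improve it when $\tau_0$ is large.

## 8. Energy decay and integrated local energy decay

In this section $u$ is $\phi$ or $S\phi$. Accordingly $\alpha=2\epsilon$ or $\alpha=20\epsilon$, so that $\|u\|_E\le\tau^{-\frac12+\alpha}$.

### 8.1. The energy identity

Let $\kappa=\frac{n-1}2-\epsilon$ and $\pi=Tu+\kappa u/\tau$. Define
$$J=\tau^{1-2\epsilon}\Big(\pi\nabla u-\tfrac12\big(g(\nabla u,\nabla u)-Vu^2\big)T+\epsilon\kappa\tau^{-2}u^2T\Big),\qquad\mathcal E(\tau)=\int_{\Sigma_\tau}g(J,\mathbf n).$$
With $Y=\tau^{-2\epsilon}S$, $\theta=\kappa\tau^{-2\epsilon}$ and $Y'=2\epsilon\kappa\tau^{-2-2\epsilon}S$, a direct computation gives
$$\begin{aligned}\operatorname{div}J={}&\tau^{1-2\epsilon}\pi Pu+\tfrac12\mathcal L_Yg(\nabla u,\nabla u)+\big(\theta-\tfrac12\operatorname{div}Y\big)g(\nabla u,\nabla u)\\&+u\,g(\nabla\theta+Y',\nabla u)+\tfrac12\big(\operatorname{div}(Y'+VY)-2\theta V\big)u^2.\end{aligned}$$
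By Lemma 3.1(a),(b), the following hold up to relative errors $O(c)+O(R^{-4})$:
$$\tfrac12\mathcal L_Yg=\tau^{-2\epsilon}(g+2\epsilon\,T\otimes T),\qquad\operatorname{div}Y=(n+1-2\epsilon)\tau^{-2\epsilon},$$
$$\nabla\theta=Y',\qquad\operatorname{div}Y'=4\epsilon\kappa^2\tau^{-2-2\epsilon}.$$
The multiples of $g(\nabla u,\nabla u)$ cancel, and the remaining main terms form a square:
$$\operatorname{div}J=\tau^{1-2\epsilon}\pi Pu+\tau^{-2\epsilon}\Big(2\epsilon\pi^2+O(c)\big(|\nabla u|^2+\tau^{-2}u^2\big)+O(R^{-4})|\nabla^{\le1}u|^2\Big).\tag{8.1}$$

### 8.2. Coercivity

**Lemma 8.1.** *There is $c_\epsilon>0$, depending only on $\epsilon,n,N$, such that*
$$\tau^{-1+2\epsilon}\mathcal E\ge c_\epsilon\|u\|_E^2-C\sum_j\big(b_j[u]^2+\tau^{-1/2}|\beta_j[u]|^2\big).$$

*Proof.* Note that $\kappa(\kappa+2\epsilon)=m^2-\epsilon^2$. If $T$ were equal to $\mathbf n$, then $2\tau^{-1+2\epsilon}\mathcal E$ would equal $\|\pi\|^2+Q_\tau(u)$, where
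$$Q_\tau(u)=\int_{\Sigma_\tau}|\bar\nabla u|^2-Vu^2-(m^2-\epsilon^2)\tau^{-2}u^2.$$
The error is at most a constant times $\int|T-\mathbf n|(|\nabla u|^2+R^{-2}u^2)$. By Lemma 3.1(a), this is $O(c)\|u\|_E^2+O(\tau^{-1+})|\beta[u]|^2$.

Since $\underline H\nu=0$, the associated bilinear form satisfies $|Q_\tau(\Psi,v)|\lesssim\tau^{-1}\|v\|_1$. So we may replace $Q_\tau(u)$ by $Q_\tau(\tilde u)$.

Choose a partition $\zeta_0^2+\sum_j\zeta_j^2=1$, with $\zeta_j=1$ for $r_j\le\tau^{1/4}$, $\zeta_j=0$ for $r_j\ge\tau^{1/2}$, and gradients $O((R\log\tau)^{-1})$. Then
$$Q_\tau(\tilde u)=\sum_{j\ge0}Q_\tau(\zeta_j\tilde u)-o(1)\|R^{-1}\tilde u\|^2.$$
For $j\ge1$ apply Lemma 2.1. This is allowed because $\langle\tilde u,Z\rangle=0$, and because $\tau^{-2}+|V-V_0|=o(R^{-2})$ on the support of $\zeta_j$.

On the support of $\zeta_0$ we have $V=o(R^{-2})$, and the metric is within a factor $1+O(c)$ of the hyperbolic metric of radius $\tau$. On that hyperbolic space, with $d$ the distance from any point,
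$$\int|\bar\nabla v|^2\ge m^2\tau^{-2}\int v^2,\qquad\int|\bar\nabla v|^2\ge\frac{(n-2)^2}4\int\frac{v^2}{d^2}.$$
For $c\ll\epsilon^2$ we conclude that $Q_\tau(\tilde u)+C\sum_jb_j[u]^2$ controls $\|\bar\nabla\tilde u\|^2+\|R^{-1}\tilde u\|^2$, with a constant depending only on $\epsilon,n,N$.

Finally, $\dot\beta[u]=\langle\pi,Z\rangle-\kappa\beta[u]/\tau$, and
$$\|T\tilde u\|\lesssim\|\pi\|+\|R^{-1}\tilde u\|+\sum_j\big(|\dot\beta_j[u]|+\tau^{-1}|\beta_j[u]|\big).$$
These control the rest of $\|u\|_E$. ∎

### 8.3. Improvement of the energy bounds

We estimate $\iint\pi Pu$ over the slab $I_\tau$, using Lemma 6.1.

- Since $\|\pi\|\lesssim\tau^{-\frac12+\alpha}$, the term $F_1$ contributes $\lesssim\tau^{-1+\alpha}$.
- The term $F_2$ occurs only when $\alpha=20\epsilon$. We have $\pi=T\tilde u+\kappa\tilde u/\tau+\dot\beta[u]\cdot\Psi+O(\tau^{-1}|\beta[u]|R^{1-n})$. So $\|R^{-3/2}\pi\|_{L^2L^2}\lesssim\tau^{-\frac12+32\epsilon}$ by (6.3) and (6.6), and the contribution is $\lesssim\tau^{-1+36\epsilon}$.
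- With the spacetime volume form, the integral of $\pi\Psi$ over a leaf is $p[u]+O(\tau^{-1/2}\|u\|_1)$. Its $L^2$ norm in time is $\lesssim\tau^{-\frac12+}$. So $\mathsf a\cdot\Psi$ contributes $\lesssim L^{-1}\tau^{-1+}$.

Each contribution is $\lesssim\tau^{-1+2\alpha-\epsilon}$.

The $R^{-4}$ term in (8.1) integrates to $O(L^2\tau^{-1+})$ over the slab, by (6.5) and (6.7). So does the part of the $O(c)$ term that involves $\beta[u]$. By (4.3), $|\mathcal E(\tau_0)|\lesssim1$.

Apply the divergence theorem, drop the term $2\epsilon\pi^2$, and sum over dyadic slabs. We get
$$\mathcal E(\tau)\le O(c)\int_{\tau_0}^\tau\tau'^{-1-2\epsilon+2\alpha}d\tau'+C\tau^{2\alpha-3\epsilon}\le\big(O(c)\epsilon^{-1}+C\tau^{-\epsilon}\big)\tau^{2\alpha-2\epsilon}.$$
By Lemma 8.1, (6.3) and (7.1),
$$\|u\|_E^2\le\big(O(c)\epsilon^{-1}c_\epsilon^{-1}+C\tau^{-\epsilon}\big)\tau^{-1+2\alpha}.$$
Taking $c$ small and then $\tau_0$ large improves the energy bounds in (5.2) and (5.3).

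### 8.4. Improvement of the local energy bounds

Where $R\gtrsim\tau$, the $L^2L^2$ norm of $R^{-3/2}\tilde u$ is bounded by $\sup_{I_\tau}\|u\|_E$. Near a neck put $U=\chi_2u$. Then $P_0U=\mathsf a\cdot\nu+F_1'+\chi_2F_2$, where
$$F_1'=\mathsf a\cdot(\Psi-\nu)+\chi_2F_1+[P_0,\chi_2]u-\chi_2(P-P_0)u.$$
We have $\|\Psi-\nu\|\lesssim\tau^{-1/2}$, and $u=\tilde u$ on the support of $\nabla\chi_2$. So the first three terms are $O(\tau^{-\frac12+\alpha})$ in $L^1L^2$.

By Lemma 3.1(e) and (6.2), the last term is bounded in $L^1L^2$ by $\||w|\nabla^2u\|_{L^1L^2}+\tau^{-1}$. For $u=\phi$ this is $O(\tau^{-1+})$, by (6.9). For $u=S\phi$, the bounds (5.4), (6.6) and (6.7) give
$$\||w|\nabla^2u\|_{L^1L^2}\lesssim\|w\|_{L^2}\Big(\tau^{1/2}\sup_{I_\tau}\|\tilde u\|_2+\|\partial_t^{\le2}\beta[u]\|_{L^2}\Big)\lesssim\tau^{-\frac12+30\epsilon}.$$

Now $U^\flat=\chi_2\tilde u+\beta[u]\cdot(\Psi-\nu)$, and the second term is negligible by (6.3). Also
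$$\langle\partial_tU^\flat,\nu\rangle=p[u]-M\dot\beta[u]+O\big(\tau^{-1/2}\|u\|_E+\tau^{-2}|\beta[u]|\big).$$
We apply Proposition 2.3, using (7.1). Its last term vanishes for $u=\phi$, and is $O(\tau^{-\frac12+18\epsilon})$ for $u=S\phi$. Therefore
$$\|\phi\|_{LE}\lesssim(\log\tau)^2\tau^{-\frac12+2\epsilon},\qquad\|S\phi\|_{LE}\lesssim(\log\tau)^2\tau^{-\frac12+30\epsilon}.$$
This completes the improvement of (5.2) and (5.3).

## 9. The top order energy estimate

It remains to improve (5.5). Put
$$\gamma=\frac{C_0+7/5}{K-1},\qquad\gamma'=\frac{C_0+2/5}K,\qquad\delta_1=\frac{\gamma'}2.$$
Both $(n+2)\gamma$ and $(n+2)\gamma'$ are at most $\epsilon$. Interpolating with (6.4) between (5.5) and the bounds (6.5), (6.7) gives
$$\|T\phi\|_k\lesssim\tau^{-\frac75+\gamma k}\ \ (k\le K),\qquad\|\phi\|_k\lesssim\tau^{-\frac25+\gamma'k}\ \ (k\le K+1),\qquad\|\phi\|_K\lesssim\tau^{C_0-\delta_1}.\tag{9.1}$$

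### 9.1. The commuted equation

Let $U=T^K\phi$, $U'=T^{K-1}\phi$ and $\Pi=-\mathcal L_Tg^{-1}$. Apply $T^K$ to (3.6), using (3.10) and the chain rule. We claim that
$$\operatorname{div}(\mathsf g\,dU)+\mathsf vU=K\operatorname{div}(\Pi\,dU')+\mathcal F,\qquad\|\mathcal F\|\lesssim\tau^{C_0-1-\delta_1},\tag{9.2}$$
where $\mathsf g=\mathscr L_{pp}$ and $\mathsf v=\operatorname{div}\mathscr L_{p\phi}-\mathscr L_{\phi\phi}$. The left side is the linearization of (3.6) at $\phi$. The terms of $\mathcal F$ are of two kinds.

*At most one factor of $\phi$ is differentiated by $T$.* Then some $T$ falls on $g$ or $A$, or the term contains a derivative of $\operatorname{div}T$. Either way there is a factor $\tau^{-1}$, by Lemma 3.1(c),(d).

Such a term contains $K+1$ derivatives of $\phi$ only when exactly one $T$ falls on the $g$ and $A$ in $\mathscr L_{pp}$. Its value at $\phi=0$ is displayed in (9.2). The remainder carries an extra factor $O(R^{-1}|\phi|+|\nabla\phi|)=O(\tau^{-2/5})$. All other terms of this kind have norm $\lesssim\tau^{-1}(1+\|\phi\|_K)$.

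*There are $d\ge2$ factors differentiated by $T$.* Each factor is controlled by some $\|T\phi\|_{k_i}$, with $k_i\le K$ and $\sum k_i\le K+1$. Here a factor $T\phi$ without further derivatives always comes with the decay of $A$. Put the highest order factor in $L^2$ and the others in $L^\infty$. By (9.1), the exponent of $\tau$ is at most
$$-\tfrac75d+\gamma\big(K+1+(d-1)n\big)=C_0+2\gamma-(d-1)\big(\tfrac75-\gamma n\big)\le C_0-\tfrac54.$$

This proves (9.2). By (6.5), (6.7) and Lemma 3.1, we also have
$$\mathsf g=g^{-1}+O(\tau^{-2/5}),\qquad\mathcal L_T\mathsf g=-\Pi+O(\tau^{-5/4}),\qquad|\mathsf v|+\tau|T\mathsf v|\lesssim1.$$

### 9.2. The energy inequality

Consider the current
$$J'=TU\,\mathsf g\,dU-\tfrac12\big(\mathsf g(dU,dU)-\mathsf vU^2\big)T-K\big(TU\,\Pi\,dU'-\Pi(dU,dU')\,T\big).$$
Using (9.2) and $TU'=U$, we find
$$\begin{aligned}\operatorname{div}J'={}&TU\,\mathcal F+K\,\Pi(dU,dU)+K\big(\mathcal L_T\Pi+(\operatorname{div}T)\Pi\big)(dU,dU')\\&-\tfrac12\big(\mathcal L_T\mathsf g+(\operatorname{div}T)\mathsf g\big)(dU,dU)+\tfrac12\operatorname{div}(\mathsf vT)U^2.\end{aligned}$$
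The only top order term with a factor $K$ is $K\,\Pi(dU,dU)$. The tensor $\Pi$ is $\mathcal L_Tg$ with raised indices. By Lemma 3.1(c), this term is therefore at least $-K\,O(c)\tau^{-1}|\nabla U|^2$. We take $c$ so small that $K\,O(c)\le1$.

By (9.1), $\|U\|+\|\nabla U'\|\lesssim\tau^{C_0-\delta_1}$. So the flux of $J'$ through $\Sigma_\tau$ is at least $\frac14\|\nabla U\|^2-C\tau^{2C_0-\delta_1}$. The divergence theorem, (4.3) and (5.5) now give
$$\|\nabla U(\tau)\|^2\le C\tau^{2C_0-\delta_1}+C_1\int_{\tau_0}^\tau\|\nabla U(\tau')\|^2\frac{d\tau'}{\tau'},$$
where $C_1$ depends only on $n$. We fix $C_0=C_1+2$. Gronwall's inequality yields
$$\|\nabla T^K\phi\|\lesssim\tau^{C_0-\delta_1/2}.\tag{9.3}$$

### 9.3. The remaining derivatives

Each term of $\nabla^{\le K-1}\mathcal N$ has $d\ge2$ factors, controlled by norms $\|\phi\|_{k_i}$ with $\sum(k_i-1)\le K$. By (9.1), its $L^2$ norm is bounded by $\tau$ to the power
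$$-\tfrac25d+\gamma'\big(K+d+(d-1)n\big)\le C_0-\tfrac14.$$
So (3.7) gives $\|\nabla^{\le K-1}\Box_g\phi\|\lesssim\tau^{C_0-\delta_1}$.

Up to terms containing $T$ and terms of lower order, $\Box_g$ is a uniformly elliptic operator on the leaves. Elliptic estimates in the charts of Lemma 3.1(a) give, for $i+k=K-1$,
$$\|\nabla^{i+2}T^k\phi\|\lesssim\|\nabla^{i+1}T^{k+1}\phi\|+\tau^{C_0-\delta_1}.$$
Starting from (9.3) and descending from $k=K-1$ to $k=0$, we obtain $\|\phi\|_{K+1}\lesssim\tau^{C_0-\delta_1/2}$. For large $\tau_0$ this improves (5.5), and the proof of Proposition 5.1 is complete. ∎
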